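\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\calclayout

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Complete flat manifolds with complex hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

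\begin{abstract}
We prove that every cocompact arithmetic lattice of the first kind in $\SU(n,1)$ acts properly discontinuously by affine transformations on some $\R^N$, and also by isometries of a flat pseudo-Hermitian space. The action is assembled from Hermite-Lorentz affine actions, none of which is proper. The same method gives proper affine actions of closed surface groups on $\R^5$.
\end{abstract}

\maketitle

\section{Introduction}

A complete flat affine manifold is the quotient of $\R^N$ by a group $\Gamma$ of affine transformations acting freely and properly discontinuously. A basic problem is to decide which groups $\Gamma$ occur. In the Euclidean case Bieberbach showed that they are virtually abelian. When the quotient is compact, the Auslander conjecture \cite{Aus} predicts that they are virtually polycyclic. Grunewald and Margulis \cite{GM} proved this in the Hermite-Lorentz case, that is for $\Gamma\le \mathrm{U}(n,1)\ltimes\C^{n+1}$, and Barucchieri \cite{Bar} classified these groups up to finite index for $n\le 3$. In this article we study the problem without compactness, as it was posed by Milnor \cite{Mil}.

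Milnor showed that all torsion free virtually polycyclic groups occur, and asked whether there are others. Margulis \cite{Mar} found proper actions of non-abelian free groups on $\R^3$, and further actions of free groups were built in \cite{AMS,Smi}. The largest known supply of examples is due to Danciger, Gu\'eritaud and Kassel \cite{DGK}: every right-angled Coxeter group acts properly on an affine space. Hence so does every group that virtually embeds in one, such as a closed surface group or the fundamental group of a closed hyperbolic $3$-manifold. This method cannot reach the cocompact lattices of the Hermite-Lorentz group $\SU(n,1)$, $n\ge2$, because by a theorem of Py \cite{Py} they do not embed in any Coxeter group. As far as we know, no proper affine action of such a lattice was known.

\begin{rema}
The obvious candidates fail. If a lattice of $\SU(n,1)$ acts affinely on $\C^{n+1}$ with the standard linear part then, by Zariski density, some element of infinite order does not have $1$ as an eigenvalue. This element has a fixed point, so the action is not proper.
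\end{rema}

We show that these non-proper Hermite-Lorentz actions can nevertheless be combined into a proper one. Recall that they are classified by $H^1(\Gamma,\C^{n+1})$, the zero class corresponding to the actions with a global fixed point. Throughout, \emph{proper} means properly discontinuous.

\begin{theo}\label{main}
Let $n\ge 2$ and let $\Gamma$ be a cocompact arithmetic lattice of $\SU(n,1)$. Assume that $H^1(\Gamma_0,\C^{n+1})\ne0$ for some subgroup $\Gamma_0$ of finite index. Then, for some $N$, the group $\Gamma$ acts properly on $\R^N$ by affine transformations, and it acts properly on $\C^{2N}$ as a subgroup of $\mathrm{U}(N,N)\ltimes\C^{2N}$.
\end{theo}

The hypothesis holds for the classical family of lattices, which exists for every $n$.

\begin{defi}
Let $k\ne\Q$ be a totally real number field and $F$ a totally imaginary quadratic extension of $k$. Take a Hermitian form on $F^{n+1}$ that has signature $(n,1)$ at one real place of $k$ and is definite at the others. The integral points of its special unitary group form a cocompact lattice of $\SU(n,1)$. The lattices commensurable with these are said to be \emph{of the first kind}.
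\end{defi}

\begin{coro}\label{firstkind}
Every lattice of the first kind in $\SU(n,1)$, $n\ge2$, acts properly by affine transformations on some $\R^N$. If it is torsion free, it is the fundamental group of a complete flat pseudo-Hermitian manifold. In particular, for every $n\geq 2$ there is a complete flat pseudo-Hermitian manifold that is homotopy equivalent to a compact complex hyperbolic manifold of complex dimension $n$.
\end{coro}

The method also gives something new for $n=1$. Mess \cite{Mess} proved that the fundamental group of a closed surface of genus at least $2$ cannot act properly on $\R^3$. Labourie \cite{Lab} and Danciger and Zhang \cite{DZ} excluded Fuchsian and Hitchin linear parts in higher dimension. The smallest dimension in which we know of an earlier example is $6$, see \cite{DGK}.

\begin{theo}\label{surface}
The fundamental group of every closed orientable surface of genus at least $2$ acts properly by affine transformations on $\R^5$.
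\end{theo}

Let us describe the idea and its sources. Properness of affine actions is usually controlled by the Margulis invariant, which Labourie \cite{Lab} and Goldman, Labourie and Margulis \cite{GLM} express as the integral of a $1$-form along geodesics. One needs this integral to have a constant sign; this is also the contraction principle behind \cite{DGK}. For a cocompact lattice whose linear part extends to the ambient group, the integrand has mean zero. We use instead a linear part that is not reductive, for which the integrand is \emph{quadratic} in a harmonic form and has a sign. The price is an obstruction in degree two cohomology. We remove it by averaging over the commensurator, a device used for other purposes in \cite{BS,Ven}. The sign is reminiscent of the domination theorem of Deroin and Tholozan \cite{DT}, and the equation solved in Section \ref{sec:surface} is of the type met by Wolf \cite{Wolf} in the second variation of length.

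\begin{rema}
Our manifolds are not compact, so the results do not decide any case of the Auslander conjecture. We do not control $N$ in Theorem \ref{main}, we do not treat lattices that are non-arithmetic or non-uniform, and we do not decide whether $5$ can be replaced by $4$ in Theorem \ref{surface}.
\end{rema}

The plan is the following. In Section \ref{sec:forms} we describe the harmonic forms that represent Hermite-Lorentz cocycles and compute the mean of their square. In Section \ref{sec:action} we build affine actions from such forms and prove a properness criterion. In Section \ref{sec:average} we show that the criterion can be met. Section \ref{sec:lattices} contains the proofs of Theorem \ref{main} and Corollary \ref{firstkind}, and an application to real hyperbolic lattices. Theorem \ref{surface} is proved in Section \ref{sec:surface}.

\section{Hermite-Lorentz cocycles and symmetric forms}\label{sec:forms}

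Until Section \ref{sec:surface} we assume $n\ge2$. Let $E=\C e_0\oplus\C^n$, with basis $e_0,\ldots,e_n$ and Hermitian form
\[h(x,y)=-x_0\overline{y_0}+x_1\overline{y_1}+\dots+x_n\overline{y_n}.\]
Let $G=\SU(h)$, let $K$ be the stabiliser of $\C e_0$, and let $Y=G/K$ be the complex hyperbolic space, with base point $o$. In the Cartan decomposition $\g=\mathfrak{k}\oplus\p$ the elements of $\p$ are the maps $X_z$, $z\in\C^n$, given by
\[X_ze_0=z,\qquad X_zv=h(v,z)e_0\quad\text{for } v\in\C^n.\]
We give $Y$ the metric induced by $B(X,X')=\frac12\Re\tr(XX')$. Put $H=X_{e_1}$ and $a_t=\exp(tH)$. The unit speed geodesics of $Y$ are the curves $t\mapsto ga_to$ with $g\in G$.

Let $V$ be a finite dimensional real $G$-module; we will use $E$ and the dual $\g^*$. To a $V$-valued $r$-form $\eta$ on $Y$ we associate the function
\[\hat\eta:G\to\mathrm{Hom}(\textstyle\bigwedge^r\p,V),\qquad \hat\eta(g)(X_1,\ldots,X_r)=g^{-1}\eta_{go}(gX_1,\ldots,gX_r).\]
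For a subgroup $\Gamma\le G$ we call $\eta$ \emph{$\Gamma$-equivariant} if $\gamma^*\eta=\gamma\eta$ for all $\gamma\in\Gamma$, that is if $\hat\eta$ is left $\Gamma$-invariant. If $\Gamma$ is a torsion free cocompact lattice, these are the forms on $\Gamma\backslash Y$ with values in the flat bundle defined by $V$, and they compute $H^*(\Gamma,V)$.

\begin{defi}
A \emph{symmetric form} is a closed $E$-valued $1$-form $\beta$ on $Y$ with the following property: for every $g\in G$ there is a complex symmetric $n\times n$ matrix $S(g)$ such that
\[\hat\beta(g)(X_z)=S(g)\bar z\in\C^n\qquad\text{for all }z\in\C^n.\]
We write $\|\beta\|=\sup_g|S(g)_{11}|$.
\end{defi}

\begin{lemm}\label{harmonic}
Let $\Gamma\le G$ be a torsion free cocompact lattice with $H^1(\Gamma,E)\ne0$. Then there is a non-zero $\Gamma$-equivariant symmetric form.
\end{lemm}

\begin{proof}
Let $\beta$ be the harmonic representative of a non-zero class. By the theorem of Matsushima and Murakami (\cite{MM}, see also \cite[Chapter II, \S2]{BW}), the Laplacian is the sum of two non-negative operators, one of which is algebraic. As a result a harmonic $1$-form satisfies, at every $g\in G$,
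\[X\,\hat\beta(g)(X')=X'\,\hat\beta(g)(X)\qquad\text{for all }X,X'\in\p.\]
Write $\hat\beta(g)(X_z)=\lambda(z)e_0+A(z)$ with $A(z)\in\C^n$. The identity reads
\[\lambda(z')z=\lambda(z)z',\qquad h(A(z'),z)=h(A(z),z').\]
Since $n\ge 2$, for $z\neq0$ we can choose $z'$ independent from $z$ over $\C$, so $\lambda=0$. The second equation says that $h(A(z),z')$ is symmetric in $z$ and $z'$. Being antilinear in $z'$, it is antilinear in both variables. Hence $A(z)=S\bar z$ with $S$ symmetric.
\end{proof}

Define a real bilinear map $\mu:E\times E\to\g^*$ by
\[\mu(x,y)(\Xi)=\Re\, h(\Xi x,y),\qquad \Xi\in\g.\]
It is $G$-equivariant and antisymmetric. The \emph{square} of a closed $E$-valued $1$-form $\beta$ is the $\g^*$-valued $2$-form
\[\omega_\beta(X,X')=2\mu(\beta(X),\beta(X')).\]
If $\beta=dw$, then the $1$-form $\mu(\beta,w)$ satisfies
\begin{equation}\label{dmu}
d\big(\mu(\beta,w)\big)=-\omega_\beta .
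\end{equation}
In particular $\omega_\beta$ is closed. Finally, let $\theta$ be the $G$-equivariant $\g^*$-valued $1$-form with $\hat\theta(X)=B(X,\cdot)$. We have
\begin{equation}\label{theta}
\hat\theta(H)(H)=1,\qquad \widehat{d\theta}(X,X')=X\cdot\hat\theta(X')-X'\cdot\hat\theta(X)=2B([X,X'],\cdot).
\end{equation}

\begin{lemm}\label{mean}
Let $\Gamma\le G$ be a cocompact lattice and $\beta$ a non-zero $\Gamma$-equivariant symmetric form. The mean of $\hat\omega_\beta$ over $\Gamma\backslash G$ equals $-\kappa\,\widehat{d\theta}$ for some $\kappa>0$.
\end{lemm}

\begin{proof}
For $k\in\SU(n)\subset K$ we have $S(gk)=k^{-1}S(g)\,{}^tk^{-1}$. The Haar measure of $\Gamma\backslash G$ is right invariant, and $\SU(n)$ acts irreducibly on symmetric matrices. By Schur's lemma there is $\kappa>0$ such that the mean of $S_{ab}\overline{S_{cd}}$ is $\kappa(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})$.

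We evaluate both sides of the statement on $(X_z,X_{z'})$ and on $\Xi\in\g$. Both vanish if $\Xi\in\p$. If $\Xi\in\mathfrak k$, it acts on $\C^n$ by a skew-Hermitian matrix $\xi$ and on $e_0$ by $-\tr\xi$. Then $\hat\omega_\beta(X_z,X_{z'})(\Xi)=2\Re\,h(\xi S\bar z,S\bar z')$, whose mean is
\[2\kappa\,\Re\big(\tr(\xi)\,h(z',z)+h(\xi z',z)\big).\]
On the other hand $[X_z,X_{z'}]$ sends $v\in\C^n$ to $h(v,z')z-h(v,z)z'$ and multiplies $e_0$ by $h(z',z)-h(z,z')$. Therefore
\begin{align*}
2B([X_z,X_{z'}],\Xi)&=\Re\big(h(\xi z,z')-h(\xi z',z)-\tr(\xi)(h(z',z)-h(z,z'))\big)\\
&=-2\,\Re\big(\tr(\xi)\,h(z',z)+h(\xi z',z)\big),
\end{align*}
because $\xi$ is skew-Hermitian. We conclude by \eqref{theta}.
\end{proof}

\section{Affine actions and a properness criterion}\label{sec:action}

\begin{defi}\label{system}
Let $\Gamma\le G$ be discrete. A \emph{$\Gamma$-system} consists of $\Gamma$-equivariant symmetric forms $\beta_1,\ldots,\beta_m$, signs $\varepsilon_1,\ldots,\varepsilon_m\in\{\pm1\}$, and a $\Gamma$-equivariant $\g^*$-valued $1$-form $\zeta$ such that
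\begin{equation}\label{integrable}
d\zeta=\sum_{j}\varepsilon_j\,\omega_{\beta_j}.
\end{equation}
The system is \emph{contracting} if
\begin{equation}\label{contracting}
\sup_{g\in G}\hat\zeta(g)(H)(H)+\sum_{\varepsilon_j=-1}\|\beta_j\|^2<0 .
\end{equation}
\end{defi}

Given a $\Gamma$-system, let $\mathbb A$ be the set of smooth maps $\sigma=(w_1,\ldots,w_m,v):Y\to E^m\times\g^*$ that solve
\begin{equation}\label{eqs}
dw_j=\beta_j,\qquad dv=\zeta+\sum_j\varepsilon_j\,\mu(\beta_j,w_j).
\end{equation}

\begin{lemm}\label{action}
The set $\mathbb A$ is an affine space, and $\sigma\mapsto\sigma(o)$ is an affine isomorphism onto $E^m\times\g^*$. The formula $(\gamma\sigma)(y)=\gamma\,\sigma(\gamma^{-1}y)$ defines an action of $\Gamma$ on $\mathbb A$ by affine transformations.
\end{lemm}

\begin{proof}
The equations \eqref{eqs} are affine in $\sigma$. Since $Y$ is contractible, each $w_j$ exists and is determined by its value at $o$. For any choice of the $w_j$, the right hand side of the last equation is closed, by \eqref{dmu} and \eqref{integrable}. So $v$ exists and is determined by its value at $o$. The formula defines a linear action of $\Gamma$ on all maps $Y\to E^m\times\g^*$, and it preserves $\mathbb A$ because $\beta_j$, $\zeta$ and $\mu$ are equivariant.
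\end{proof}

\begin{rema}
Each projection $\sigma\mapsto w_j$ is equivariant with respect to a Hermite-Lorentz action of $\Gamma$ on $E$. Thus $\mathbb A$ fibres over a product of $m$ Hermite-Lorentz spaces, with fibre $\g^*$.
\end{rema}

\begin{prop}\label{proper}
If the system is contracting, then $\Gamma$ acts properly on $\mathbb A$.
\end{prop}

\begin{proof}
Let $-c<0$ be the left hand side of \eqref{contracting}. Fix $\sigma\in\mathbb A$ and $g\in G$, and read $\sigma$ in the moving frame along the geodesic $ga_to$:
\[(W_1(t),\ldots,W_m(t),V(t))=(ga_t)^{-1}\sigma(ga_to).\]
Let $p_j(t)$ and $q_j(t)$ be the coordinates of $W_j(t)$ along $e_0$ and $e_1$. Let $b_j(t)=S_j(ga_t)_{11}$, where $S_j$ is the matrix function of $\beta_j$. We claim that the real function
\[\ell(t)=V(t)(H)+\sum_j\Re\big(p_j(t)\overline{q_j(t)}\big)\]
satisfies $\ell'\le-c$.

From \eqref{eqs} we get $W_j'=-HW_j+\hat\beta_j(ga_t)(H)$. The vector $\hat\beta_j(ga_t)(H)$ has coordinates $0$ and $b_j$ along $e_0$ and $e_1$. The map $H$ exchanges $e_0$ and $e_1$ and kills the other basis vectors. Hence
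\[p_j'=-q_j,\qquad q_j'=-p_j+b_j,\qquad \mu\big(\hat\beta_j(ga_t)(H),W_j\big)(H)=\Re\,h(b_je_0,W_j)=-\Re(b_j\overline{p_j}).\]
Since $\Ad(a_t)H=H$, the last equation of \eqref{eqs} gives
\[V(H)'=\hat\zeta(ga_t)(H)(H)-\sum_j\varepsilon_j\Re(b_j\overline{p_j}).\]
Adding the derivatives of the terms $\Re(p_j\overline{q_j})$, we obtain
\[\ell'=\hat\zeta(ga_t)(H)(H)+\sum_j\Big((1-\varepsilon_j)\Re(b_j\overline{p_j})-|p_j|^2-|q_j|^2\Big).\]
The $j$-th summand is at most $0$ if $\varepsilon_j=1$, and at most $|b_j|^2$ if $\varepsilon_j=-1$. This proves the claim.

Now fix a $K$-invariant norm on $E^m\times\g^*$ and $R>0$. Suppose that $\gamma\in\Gamma$ and $\sigma\in\mathbb A$ satisfy $|\sigma(o)|\le R$ and $|(\gamma\sigma)(o)|\le R$. Write $\gamma^{-1}=ka_Tk'$ with $k,k'\in K$ and $T\ge0$, and apply the claim with $g=k$. At the times $0$ and $T$ the moving frame gives the vectors
\[k^{-1}\sigma(o)\qquad\text{and}\qquad k'\gamma\,\sigma(\gamma^{-1}o)=k'(\gamma\sigma)(o),\]
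both of norm at most $R$. So $|\ell(0)|$ and $|\ell(T)|$ are bounded by a constant $C(R)$, and $cT\le 2C(R)$. Since $\Gamma$ is discrete, only finitely many $\gamma$ satisfy this bound.
\end{proof}

\section{Averaging over the commensurator}\label{sec:average}

The square of a symmetric form need not be exact, and if it is, a primitive need not satisfy \eqref{contracting}. We solve both problems by approximating $-\kappa\,d\theta$ by sums of squares. The only property of arithmetic lattices that we use is that the commensurator $\Comm(\Gamma)$ is dense in $G$, see \cite{Bor}.

\begin{lemm}\label{hecke}
Let $\Gamma\le G$ be a cocompact arithmetic lattice and $F$ a smooth function from $\Gamma\backslash G$ to a Euclidean vector space. Let $\mathcal S$ be the set of left $\Gamma$-invariant functions that are finite convex combinations of translates $g\mapsto F(cg)$, with $c\in\Comm(\Gamma)$. Then the constant function equal to the mean of $F$ belongs to the $C^\infty$ closure $\overline{\mathcal S}$.
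\end{lemm}

\begin{proof}
Left invariant differential operators commute with left translations, so each of them is uniformly bounded on $\mathcal S$. Hence the convex set $\overline{\mathcal S}$ is compact in $C^\infty(\Gamma\backslash G)$. It has a unique element $F_0$ of least $L^2$ norm.

Let $c\in\Comm(\Gamma)$, and let $\gamma_1=1,\gamma_2,\ldots,\gamma_d$ represent the cosets in $(\Gamma\cap c^{-1}\Gamma c)\backslash\Gamma$. The Hecke operator
\[(T_cf)(g)=\frac1d\sum_{i=1}^d f(c\gamma_ig)\]
is continuous on $C^\infty(\Gamma\backslash G)$ and preserves $\mathcal S$, hence also $\overline{\mathcal S}$. The functions $f(c\gamma_i\,\cdot)$ are invariant under a subgroup $\Gamma_1\le\Gamma$ of finite index. For the Haar probability measure of $\Gamma_1\backslash G$, each of them has the same mean and the same $L^2$ norm as $f$. So $T_c$ does not increase the norm, and $T_cF_0=F_0$ by uniqueness. As $F_0$ is then the average of $d$ functions that have the same norm as $F_0$, strict convexity forces all of them to equal $F_0$. In particular $F_0(cg)=F_0(g)$.

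Since $\Comm(\Gamma)$ is dense, $F_0$ is constant. All the elements of $\overline{\mathcal S}$ have the same mean as $F$, and the lemma follows.
\end{proof}

\begin{prop}\label{existence}
Let $\Gamma\le G$ be a torsion free cocompact arithmetic lattice with $H^1(\Gamma,E)\ne0$. Then there is a contracting $\Gamma'$-system for some subgroup $\Gamma'\le\Gamma$ of finite index.
\end{prop}

\begin{proof}
Let $\beta$ be given by Lemma \ref{harmonic} and $\kappa$ by Lemma \ref{mean}. For $c\in\Comm(\Gamma)$ put $\beta^c=c^{-1}(c^*\beta)$, so that $\widehat{\beta^c}(g)=\hat\beta(cg)$. This is a symmetric form, it is equivariant under $\Gamma\cap c^{-1}\Gamma c$, and $\|\beta^c\|=\|\beta\|<\infty$.

We apply Lemma \ref{hecke} to $F=\hat\omega_\beta$. The elements of $\mathcal S$ correspond to the $\Gamma$-equivariant closed $2$-forms that can be written as finite sums
\begin{equation}\label{convex}
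\sum_\nu t_\nu\,\omega_{\beta^{c_\nu}},\qquad t_\nu\ge0,\quad\sum_\nu t_\nu=1 .
\end{equation}
By Lemmas \ref{hecke} and \ref{mean}, a sequence $\omega_k$ of such forms converges to $-\kappa\,d\theta$ in the $C^\infty$ topology on $\Gamma\backslash Y$. The form $\theta$ is $\Gamma$-equivariant, so the classes $[\omega_k]$ tend to $0$ in the finite dimensional space $H^2(\Gamma,\g^*)$.

Choose once and for all $\eta_1,\ldots,\eta_r\in\mathcal S$ whose classes form a basis of the subspace spanned by the classes of the elements of $\mathcal S$. Then $[\omega_k]=\sum_is_{k,i}[\eta_i]$, where each $s_{k,i}$ tends to $0$. The forms
\[\omega_k-\sum_i s_{k,i}\,\eta_i+\kappa\,d\theta\]
are exact on $\Gamma\backslash Y$ and tend to $0$ in the $C^\infty$ topology. By Hodge theory on this compact manifold, they have $\Gamma$-equivariant primitives $\tau_k$ that tend to $0$ uniformly. Put $\zeta_k=-\kappa\theta+\tau_k$, so that
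\begin{equation}\label{dzeta}
d\zeta_k=\omega_k-\sum_is_{k,i}\,\eta_i .
\end{equation}

Expand $\omega_k$ and the $\eta_i$ as in \eqref{convex}, and use $t\,\omega_{\beta^c}=\omega_{\sqrt t\beta^c}$ for $t\geq 0$. The right hand side of \eqref{dzeta} takes the form $\sum_j\varepsilon_j\omega_{\beta_j}$, where the $\beta_j$ are finitely many real multiples of forms $\beta^c$. They are all equivariant under one subgroup $\Gamma'\le\Gamma$ of finite index, depending on $k$. So we have a $\Gamma'$-system. The negative signs come only from the $\eta_i$, hence
\[\sum_{\varepsilon_j=-1}\|\beta_j\|^2\le\|\beta\|^2\sum_i|s_{k,i}|\longrightarrow0 .\]
By \eqref{theta}, $\hat\zeta_k(g)(H)(H)$ tends to $-\kappa$ uniformly in $g$. Thus \eqref{contracting} holds for $k$ large.
\end{proof}

\section{Lattices and flat pseudo-Hermitian manifolds}\label{sec:lattices}

\begin{lemm}\label{induction}
If a subgroup $\Gamma'\le\Gamma$ of finite index acts properly on a finite dimensional affine space, then so does $\Gamma$.
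\end{lemm}

\begin{proof}
Let $\mathbb A$ be the space on which $\Gamma'$ acts. The maps $f:\Gamma\to\mathbb A$ such that $f(\gamma'x)=\gamma'f(x)$ for $\gamma'\in\Gamma'$ form a finite dimensional affine space. The group $\Gamma$ acts on it by $(\gamma f)(x)=f(x\gamma)$. The map $f\mapsto f(1)$ is $\Gamma'$-equivariant, so $\Gamma'$ acts properly, and therefore so does $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Selberg's lemma $\Gamma_0$ has a torsion free subgroup of finite index. Restriction to this subgroup is injective on $H^1(\Gamma_0,E)$, so Proposition \ref{existence} applies to it. By Proposition \ref{proper} and Lemma \ref{induction}, $\Gamma$ acts properly on some $\R^N$ by affine maps $x\mapsto L_\gamma x+u_\gamma$. Let it act on $\C^N\times\C^N$ by
\[\gamma(x,y)=(L_\gamma x+u_\gamma,\ {}^tL_\gamma^{-1}y).\]
The linear part preserves the Hermitian form ${}^tx\,\bar y+{}^ty\,\bar x$, which has signature $(N,N)$. The action is proper because the projection $(x,y)\mapsto\Re x$ is equivariant.
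\end{proof}

To verify the hypothesis we use the following result of Borel and Wallach, which extends Kazhdan's theorem \cite{Kaz} to non-trivial coefficients. The standard module and its dual are isomorphic as real modules, so it does not matter which of the two is used.

\begin{theo}[{\cite[Chapter VIII, \S5]{BW}}]\label{BW}
Let $\Gamma\le\SU(n,1)$ be a lattice of the first kind and let $V$ be a symmetric power of the standard representation. Then $H^1(\Gamma_0,V)\ne0$ for some subgroup $\Gamma_0\le\Gamma$ of finite index.
\end{theo}

\begin{proof}[Proof of Corollary \ref{firstkind}]
By Theorem \ref{BW} with $V=\C^{n+1}$, Theorem \ref{main} applies. If $\Gamma$ is torsion free, its proper action on $\C^{2N}$ is free. The quotient is a complete flat pseudo-Hermitian manifold with fundamental group $\Gamma$. It is aspherical, hence homotopy equivalent to $\Gamma\backslash Y$.
\end{proof}

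The conclusion passes to subgroups. This gives a statement about real hyperbolic lattices. For those defined by quadratic forms it also follows from \cite{DGK} and \cite{BHW}. The ones defined over quaternion algebras are, as far as we know, not known in general to embed virtually in right-angled Coxeter groups.

\begin{coro}
Let $k\ne\Q$ be a totally real number field. Let $\mathbf H$ be the special orthogonal group of a quadratic form over $k$, or the special unitary group of a skew-Hermitian form over a quaternion algebra over $k$. Assume that $\mathbf H$ is $\SO(n,1)$, $n\geq2$, at one real place and is compact at the others. Then every arithmetic subgroup of $\mathbf H$ acts properly by affine transformations on some $\R^N$.
\end{coro}

\begin{proof}
By Corollary \ref{firstkind} and Lemma \ref{induction}, it is enough to embed $\mathbf H$ over $k$ in a special unitary group that defines lattices of the first kind. We recall this classical embedding, compare \cite{RV}. A quadratic form extends to a Hermitian form over $k(\sqrt{-1})$ with the same signatures.

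Let now $f$ be a skew-Hermitian form on $D^r$, where $D$ is the quaternion algebra and $2r=n+1$. The algebra $D$ splits at every real place, since $\SO^*(2r)$ is neither compact nor isomorphic to $\SO(n,1)$. Choose a pure quaternion $i\in D$ whose square is totally negative, and write $D=F\oplus jF$ with $F=k(i)$. If $f_1$ is the $F$-component of $f$, then $if_1$ is a non-zero $\mathbf H$-invariant Hermitian form on $D^r\cong F^{n+1}$. At each real place this space is the complexification of the standard module of a real orthogonal group. That module is absolutely irreducible, so $if_1$ is a real multiple of the extension of the corresponding quadratic form. Hence it has the required signatures, up to sign.
\end{proof}

\section{Surface groups in dimension $5$}\label{sec:surface}

For surfaces the obstruction can be removed by solving a scalar equation. So no averaging is needed, and one holomorphic form is enough.

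\begin{proof}[Proof of Theorem \ref{surface}]
Realise the surface group as a torsion free cocompact lattice $\Gamma\le\SL(2,\R)$, by lifting a Fuchsian representation. Let $\mathbb H$ be the upper half-plane, with coordinate $z=x+iy$, area form $dA=y^{-2}dx\wedge dy$ and Laplacian $\Delta=y^2(\partial_x^2+\partial_y^2)$. Let $e_1,e_2$ be the standard basis of $\R^2$, and write the product $\R^2\times\R^2\to S^2\R^2$ multiplicatively.

\emph{The action.} The automorphy factor $(cz+d)^3$ defines a line bundle of degree $3(g-1)$ on $\Gamma\backslash\mathbb H$, where $g\ge 2$ is the genus. By Riemann-Roch there is a non-zero holomorphic function $\varphi$ with $\varphi(\gamma z)=(cz+d)^3\varphi(z)$ for $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$. Put
\[\Phi=\varphi(z)(ze_1+e_2)\,dz,\qquad\beta=\Re\,\Phi,\qquad\alpha=\Re(i\Phi),\qquad P(z)=\frac{(ze_1+e_2)(\bar ze_1+e_2)}{2y}.\]
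The $\R^2$-valued forms $\alpha$ and $\beta$ are closed and $\Gamma$-equivariant. The map $P:\mathbb H\to S^2\R^2$ is $\SL(2,\R)$-equivariant and satisfies $\Delta P=2P$. From $\Phi\wedge\overline\Phi=-2i\,\alpha\wedge\beta$ we get
\[\alpha\wedge\beta=2y^3|\varphi|^2P\,dA .\]
The function $y^3|\varphi|^2$ is $\Gamma$-invariant. Let $u$ be the $\Gamma$-invariant solution of
\[2u-\Delta u=2y^3|\varphi|^2 .\]
By the strong maximum principle, $u_0=\min u>0$. With the Hodge star $*dx=dy$, $*dy=-dx$, put $\zeta=u*\!dP-P*\!du$. This form is $\Gamma$-equivariant, and
\[d\zeta=(u\Delta P-P\Delta u)\,dA=\alpha\wedge\beta .\]
Consider the equations
\[dw=\beta,\qquad dv=\zeta+\alpha\,w\]
for maps $\sigma=(w,v):\mathbb H\to\R^2\times S^2\R^2$. They are integrable, because $d(\alpha w)=-\alpha\wedge\beta$. As in Lemma \ref{action}, their solutions form an affine space $\mathbb A$ of dimension $5$, on which $\Gamma$ acts by affine transformations.

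\emph{Properness.} We first work along the geodesic $z(t)=ie^t=a_t\,i$, where now $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$. Put $f(t)=-e^{3t/2}\varphi(ie^t)$, $\epsilon_1=e^{t/2}e_1$ and $\epsilon_2=e^{-t/2}e_2$. Then $\Phi(\dot z)=f\epsilon_1-if\epsilon_2$, so
\[\beta(\dot z)=(\Re f)\epsilon_1+(\Im f)\epsilon_2,\qquad\alpha(\dot z)=-(\Im f)\epsilon_1+(\Re f)\epsilon_2 .\]
On the imaginary axis $*dP(\dot z)=e_1e_2$, and the coefficient of $e_1e_2$ in $P$ vanishes. So the coefficient of $e_1e_2$ in $\zeta(\dot z)$ is $u$. For $\sigma\in\mathbb A$ write $w(z(t))=p\,\epsilon_1+q\,\epsilon_2$, and let $s$ be the coefficient of $e_1e_2=\epsilon_1\epsilon_2$ in $v(z(t))$. The equations give
\[p'=\Re f-\tfrac12p,\qquad q'=\Im f+\tfrac12q,\qquad s'=u+p\,\Re f-q\,\Im f .\]
Hence $\ell=s-\frac12p^2+\frac12q^2$ satisfies
\[\ell'=u+\tfrac12(p^2+q^2)\ge u_0 .\]
Note that $\ell(t)$ is a fixed polynomial function of $a_t^{-1}\sigma(a_t\,i)$.

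Translating all the data by an element $g\in\SL(2,\R)$ replaces $\varphi$ by another holomorphic function and $u$ by $u\circ g$. So the same inequality holds along every geodesic $ga_t\,i$, in the moving frame $ga_t$. We conclude as in the last paragraph of the proof of Proposition \ref{proper}: if $\sigma$ and $\gamma\sigma$ lie in a given compact subset of $\mathbb A$, then the distance from $i$ to $\gamma^{-1}i$ is bounded. Hence the action is proper.
\end{proof}

\end{document}
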